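\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{Approximate subgroups, dp-rank, and Pillay's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pf}{\noindent{\em Proof. }}
\begin{document}
\maketitle

\begin{abstract}
We extend Pillay's conjecture, together with compact domination, from definably compact groups to groups generated by definably compact approximate subgroups, in an arbitrary $o$-minimal structure. The hypothesis is also necessary, and over a real closed field it amounts to a condition on the eigenvalues of the adjoint representation. We also prove that if $X$ is a symmetric definable subset of an abelian group of dp-rank $n$, then $2nX$ is an approximate subgroup, and that $2n$ is optimal. This settles the conjecture of Eleftheriou and Peterzil on definably generated abelian groups.
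\end{abstract}

\section{Introduction}

Let $G$ be a definably compact group in a saturated $o$-minimal expansion of a real closed field. Hrushovski, Peterzil and Pillay \cite[Theorem 8.1]{HPP} proved that $G$ has finitely satisfiable generics ($fsg$) and that $G/G^{00}$ is a compact Lie group of dimension $\dim G$, as Pillay had conjectured. Their further conjecture, that $G/G^{00}$ compactly dominates $G$, was proved in \cite{HP} and \cite{HPP2}. The dimension statement was extended to all $o$-minimal structures in \cite{EMPRT}. Our purpose is to remove the assumption that the group is definable.

Groups which are only increasing unions of definable sets appear in Section 7 of \cite{HPP}. There a Lie quotient of the right dimension is found for the group generated by a suitably small neighbourhood of the identity in a definable group. That quotient is always a vector group. Eleftheriou and Peterzil \cite{EP} obtained the dimension statement for connected abelian groups generated by a definably compact set, in expansions of ordered groups, {\em assuming} that a generic definable subset exists. They conjectured that every connected, definably generated abelian group has such a subset and is divisible. This was proved for subgroups of $(R^n,+)$ in \cite{EP2}, under a convexity hypothesis in \cite{BEM}, and for semialgebraically generated subgroups of semialgebraic groups in \cite{BEP}. For nonabelian approximate subgroups there are the Lie model theorems of \cite{Hr} and \cite{MW}. These start from an invariant measure, which we do not have in advance, and they do not identify the dimension.

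We prove the following (Theorem \ref{main}).

\medskip\noindent
(*) {\em Let $U$ be a connected locally definable group in a saturated $o$-minimal structure. Then $U$ is generated by a definably compact approximate subgroup if and only if $U$ has $fsg$, if and only if $U/U^{00}$ exists, is a Lie group of dimension $\dim U$, and compactly dominates $U$. Over a real closed field, this happens exactly when $U$ is generated by a definably compact set and all eigenvalues of all $\Ad(g)$ are finite.}

\medskip\noindent
The conjecture of Eleftheriou and Peterzil follows, in every $o$-minimal structure, from a statement which does not mention $o$-minimality (Theorem \ref{dp}).

\medskip\noindent
(**) {\em In an NIP theory, let $X\ni0$ be a symmetric definable subset of an Ind-definable abelian group of dp-rank at most $n$. Then $2nX$ is an approximate subgroup.}

\medskip
Section 2 contains generalities on compact domination. In Section 3 we prove (**) and its consequences for abelian groups. Section 4 deals with central extensions, Section 5 with groups of matrices with finite entries, and Section 6 with the adjoint representation. The pieces are assembled in Section 7.

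\medskip\noindent
{\em Guide to the proof of (*).} We treat the centre $Z$ of $U$ and the quotient $U/Z$ separately. Over a field, Lemmas \ref{eigen} and \ref{lattice} represent $U/Z$ by matrices with finite entries. Such a group may have many different infinitesimal scales, and Lemma \ref{step} finds them one at a time. It produces a chart whose standard part is a chart of the Lie quotient. The centre is handled by (**), which reduces it to a definable abelian group. This is the only case of Pillay's conjecture that we quote (Fact \ref{known}). Proposition \ref{ext} joins the two parts, and Proposition \ref{trich} removes the field.

\medskip\noindent
We work in a large saturated model $\bar M$, and ``definable'' allows parameters. An {\em Ind-definable group} is an increasing union $U=\bigcup_{m<\omega}U_m$ of definable sets, with the group operations definable on each $U_m$. Definable and type-definable subsets of $U$ are required to lie in some $U_m$. A definable subset is {\em generic} if finitely many of its left translates cover any given definable subset; {\em right generic} is defined likewise. A symmetric definable set $X\ni1$ is an {\em approximate subgroup} if finitely many left translates of $X$ cover $X\cdot X$, equivalently if $X$ is generic in $\langle X\rangle$. We write $X^m$, or additively $mX$, for product sets. If $Y$ is generic in $U$ and $N$ is a relatively definable subgroup, then $N\cap Y^{-1}Y$ is generic in $N$.

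The group $U$ has $fsg$ if there are a global type $p$, containing a definable subset of $U$, and a small model in which all left translates of $p$ are finitely satisfiable. The smallest type-definable subgroup of bounded index, when there is one, is $U^{00}$. It is normal, and $L_U=U/U^{00}$ is locally compact and $\sigma$-compact in the logic topology. Under the projection $\pi$, type-definable sets have compact images and compact sets have type-definable preimages. Assuming NIP, $U^{00}$ exists as soon as some type-definable subgroup has bounded index. See \cite[Section 7]{HPP}.

\section{Locally definable groups and compact domination}

In this section $\bar M$ is $o$-minimal. An Ind-definable group is {\em locally definable} if all the $U_m$ lie in one power of $\bar M$, and then $\dim U=\max_m\dim U_m$. Such a group has a canonical manifold topology, for which locally definable homomorphisms are continuous. It is {\em connected} if it has no proper locally definable subgroup of bounded index, equivalently if it is an increasing union of definably connected sets. We call $U$ {\em complete} if every definable curve in $U$ has limits at its ends. We use two results of Edmundo \cite[Corollary 8.1 and Theorem 5.2]{Ed}.

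\begin{Fact}\label{ed}
Let $U$ be locally definable.

\noindent (i) Every definable family of nonempty subsets of $U$ has a definable choice function whose value depends only on the set.

\noindent (ii) If $U$ is not complete, it has a one-dimensional torsion-free definable subgroup. Such a subgroup is a definably ordered group.
\end{Fact}

By (i), a group generated by a definably compact set is complete, and completeness passes to images under locally definable homomorphisms. It also passes to closed subgroups. In a complete group the closure of a definable set is definably compact. A generic subset of a connected group generates it. Hence a connected $U$ is generated by a definably compact approximate subgroup if and only if it is complete and has a generic subset.

If $U^{00}$ exists and $Y\subseteq U$ is definable, let $\partial Y$ be the compact set $\pi(Y)\cap\pi(U\setminus Y)$. ``Null'' and ``almost every'' refer to Haar measure.

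\begin{Definition}\label{LD}{\em
A locally definable group $U$ is {\em Lie dominated} if $U^{00}$ exists, $L_U$ is a Lie group of dimension $\dim U$, and $\partial Y$ is null for every definable $Y\subseteq U$.}
\end{Definition}

The last clause is compact domination in the sense of \cite[Section 9]{HPP}, with a locally compact dominating group. A locally definable subgroup of countable index is relatively definable, by saturation. If such a subgroup is Lie dominated, then so is $U$.

\begin{Lemma}\label{ae}
Let $U$ be Lie dominated, $D\subseteq U$ definable, and $f:D\to U'$ definable, where $L_{U'}$ exists and is a Lie group. Then $\pi\circ f$ is constant on almost every coset of $U^{00}$ contained in $D$.
\end{Lemma}
\pf As $L_{U'}$ is second countable, there are countably many definable sets $Y_i\subseteq U'$ such that, of any two distinct cosets of $U'^{00}$, one lies inside and the other outside some $Y_i$. Discard the null sets $\partial f^{-1}(Y_i)$.\qed

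\medskip
The next lemma is the analogue of the smoothness of a product of smooth measures \cite{HPS}.

\begin{Lemma}\label{prod}
If $U_1$ and $U_2$ are Lie dominated, so is $U_1\times U_2$.
\end{Lemma}
\pf Clearly $(U_1\times U_2)^{00}=U_1^{00}\times U_2^{00}$, so only domination needs proof. Let $Y\subseteq D\times E$, with all three sets definable. Let $M_0$ be a small model which contains all parameters and meets every coset of $U_2^{00}$. Fix a real $\epsilon>0$.

For $x\in D$ choose an open $O_x\supseteq\partial Y_x$ of measure less than $\epsilon$. Then $\pi(E)\setminus O_x$ is the union of compact sets $P$ and $P'$ with $\pi^{-1}(P)\subseteq Y_x$ and $\pi^{-1}(P')\cap Y_x=\emptyset$. These preimages are type-definable over $M_0$. So they are contained in $M_0$-definable sets $A\subseteq Y_x$ and $A'\subseteq U_2\setminus Y_x$ respectively. The set
$$D_x=\{x'\in D: A\subseteq Y_{x'},\ A'\cap Y_{x'}=\emptyset\}$$
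is $M_0$-definable and contains $x$. By saturation, finitely many $D_{x_i}$ cover $D$.

Outside the null set $\bigcup_i\partial D_{x_i}$, a coset of $U_1^{00}$ which meets $D$ is contained in some $D_{x_i}$. The fibre of $\partial Y$ over that coset lies in $O_{x_i}$. By Fubini's theorem, the measure of $\partial Y$ is at most $\epsilon$ times that of $\pi(D)$.\qed

\medskip
We will twice recognize $U^{00}$ by the following observation.

\begin{Lemma}\label{coset}
Let $A,B,C$ be nonempty subsets of a group, with $aB=C=Ab$ for all $a\in A$, $b\in B$. Then there is a subgroup $H$ with $A=aH$ and $B=Hb$ for all such $a,b$.
\end{Lemma}
\pf The set $H=a^{-1}Cb^{-1}=a^{-1}A=Bb^{-1}$ depends on neither $a$ nor $b$. It contains $1$, and for $h=a^{-1}a'\in H$ we have $hH=a^{-1}a'(a'^{-1}A)=H$.\qed

\medskip
The last result of this section adapts Proposition 9.3 and Remark 3 of Section 8 in \cite{HPP}.

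\begin{Proposition}\label{fsg}
(i) A Lie dominated group has $fsg$.

\noindent (ii) A locally definable group with $fsg$ is complete and has a generic subset.
\end{Proposition}
\pf (i) The definable sets with null image form a translation invariant ideal. Choose a global type $p$ which contains a definable subset of $U$ and avoids this ideal. By domination, every definable subset of $U$ in a translate of $p$ contains a coset of $U^{00}$. So any small model meeting all cosets witnesses $fsg$.

(ii) Let $p$ and $M_0$ witness $fsg$, and let $Y\in p$. Every left translate of $Y$ meets $U(M_0)$, so $U=Y\cdot U(M_0)$. By saturation $Y^{-1}$ is generic.

Suppose $U$ is not complete, and take an ordered subgroup $P$ from Fact \ref{ed}(ii). Let $D$ be a definable set of representatives for the cosets $Py$, $y\in Y$. Enlarge $M_0$ so that $P$, its ordering and $D$ are defined over it. Reversing the ordering if necessary, $P^{\geq1}D\in p$. If $t\in P$ exceeds every element of $P(M_0)$, then $tP^{\geq1}D$ has no point in $M_0$, a contradiction.\qed

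\section{Abelian groups of finite dp-rank}

Here we assume only NIP, until Corollary \ref{EPconj}. An Ind-definable group has dp-rank at most $n$ if all its definable subsets do. In an $o$-minimal structure dp-rank is bounded by dimension. We use the following characterization, from \cite{KOU}; see also \cite[Chapter 4]{Guide}.

\begin{Fact}\label{kou}
Let $s$ lie in an $A$-definable set of dp-rank at most $n$, and let finitely many infinite sequences be mutually indiscernible over $A$. Then, after at most $n$ of the sequences are removed, the rest are mutually indiscernible over $As$.
\end{Fact}

\begin{Theorem}\label{dp}
Let $U$ be an abelian Ind-definable group of dp-rank at most $n$, generated by a symmetric definable set $X\ni0$. Then $2nX$ is generic in $U$, and $U^{00}$ exists.
\end{Theorem}
\pf Name the parameters. Suppose that finitely many translates of $2nX$ do not cover $kX$. Then $kX$ has an infinite subset in which no difference of distinct elements lies in $2nX$. Write its elements as sums of $k$ elements of $X$. Ramsey's theorem and compactness give an indiscernible sequence of $k$-tuples from $X$,
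$$a_{i,t}=(a^1_{i,t},\dots,a^k_{i,t}),\qquad (i,t)\in\Q\times\Z\ \text{ ordered lexicographically},$$
such that, with $g_j=a^j_{0,0}-a^j_{0,1}$, we have
\begin{equation}\label{bad}
g=g_1+\dots+g_k\notin 2nX.
\end{equation}
Call $I_i=(a_{i,t})_{t\in\Z}$ the $i$th {\em row}. Any finitely many rows are mutually indiscernible over the other rows.

\medskip\noindent
{\em Claim 1.} There are pairwise disjoint $n$-element sets $F_1,\dots,F_k\subseteq\Q\setminus\{0\}$ with the following property. Let $\sigma_j=\sum_{i\in F_j}a^j_{i,0}$, and let $A_j$ be the union of the rows with index outside $F_j\cup\{0\}$. Then $I_0$ is indiscernible over $A_j$ together with $s_j=\sigma_j+a^j_{0,0}$.

\pf Fix $j$, take any $n+1$ rows, and let $s$ be the sum of their entries $a^j_{i,0}$. By Fact \ref{kou}, one of these rows is indiscernible over $s$ and the rows which were not taken. Every order automorphism of $\Q$ induces an elementary permutation of the array. So we may move the index of this row to $0$, and the other $n$ indices to rationals not yet used.\qed

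\medskip\noindent
{\em Claim 2.} $\sigma_j+g_j\equiv_{A_jI_0}\sigma_j$.

\pf Let $I_0^+=(a_{0,t+1})_{t\in\Z}$. By Claim 1, $(s_j,I_0)\equiv_{A_j}(s_j,I_0^+)$. On each side, subtract from $s_j$ the $j$th coordinate of the term of index $0$ of the sequence. This gives
$$(\sigma_j,I_0)\equiv_{A_j}(\sigma_j+g_j,I_0^+).$$
Also $(\sigma_j,I_0)\equiv_{A_j}(\sigma_j,I_0^+)$, since $I_0$ is indiscernible over the other rows. As $I_0^+$ enumerates the same set as $I_0$, the claim follows.\qed

\medskip
Let $F=\bigcup_jF_j$ and $\sigma=\sum_j\sigma_j$, and let $B$ be the union of the rows with index outside $F$. For $l\neq j$, the element $\sigma_l$ is definable over $A_j$. So Claim 2 gives $\sigma+g_j\equiv_B\sigma$. Since $g_j$ is definable over $B$, translation by $g_j$ permutes the types over $B$, and we have shown that it fixes $tp(\sigma/B)$. This holds for every $j$, so
\begin{equation}\label{stab}
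\sigma+g\equiv_B\sigma.
\end{equation}

\noindent
{\em Claim 3.} $\sigma\in b+nX$ for some $b$ definable over $B$.

\pf Choose pairwise disjoint open intervals $J_i\ni i$, for $i\in F$, and points $i'\in J_i\setminus\{i\}$. The sequences $(a_{u,0})_{u\in J_i}$ are mutually indiscernible. By Fact \ref{kou} there is $F'\subseteq F$ with $|F\setminus F'|\leq n$ such that those with $i\in F'$ are mutually indiscernible over $\sigma$. Write $j(i)=j$ for $i\in F_j$. Then $\sigma-\sum_{i\in F'}a^{j(i)}_{i,0}\in nX$. By indiscernibility, $\sigma-\sum_{i\in F'}a^{j(i)}_{i',0}\in nX$ too, and no $i'$ is in $F$.\qed

\medskip
By (\ref{stab}) and Claim 3, both $\sigma$ and $\sigma+g$ lie in $b+nX$. So $g\in2nX$, contradicting (\ref{bad}). Thus $2nX$ is generic.

Abelian groups are supramenable \cite{Wagon}: there is an invariant finitely additive measure on all subsets of $U$ which gives $2nX$ measure $1$. By \cite{MW}, an approximate subgroup carrying such a measure has, inside its fourth power, a type-definable subgroup of bounded index in the group it generates. By NIP, $U^{00}$ exists.\qed

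\begin{Example}{\em
The constant $2n$ is optimal for every $n\geq1$. Let $K$ be a saturated elementary extension of $\Q_5$. It is dp-minimal \cite{DGL}, so $K^n$ has dp-rank $n$. Let $X$ consist of the vectors with one coordinate a square and the others zero. As $-1$ is a square, $X$ is symmetric and generates $K^n$. Every element of $(2n-1)X$ has a coordinate which is a square (possibly zero). Given a finite $F\subseteq K^n$, a vector whose coordinates are nonsquares of sufficiently negative valuation therefore lies outside $F+(2n-1)X$.}
\end{Example}

\begin{Corollary}\label{centralgen}
Let $U$ be a definably generated Ind-definable group of finite dp-rank, and let $\rho:U\to V$ be a surjective Ind-definable homomorphism with central kernel. If $V$ has a generic subset, so does $U$. In particular, if $U$ is nilpotent then it has a generic subset.
\end{Corollary}
\pf Let $X\ni1$ be a symmetric definable generating set, and choose $m$ with $\rho(X^m)$ generic. Then $X^{m+1}\subseteq FX^mE$, with $F$ finite and $E\ni1$ a symmetric definable subset of $\ker\rho$. By Theorem \ref{dp}, $E^{j+1}\subseteq F'E^j$ for some $j$ and some finite $F'\subseteq\ker\rho$. The set $Y=X^mE^j$ satisfies $YX\subseteq FF'Y$. So $YX^i\subseteq(FF')^iY$ for all $i$, and $Y$ is generic.

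For the last statement, use induction on the nilpotency class. The centre is the centralizer of $X$, so the quotient by it is Ind-definable in $\bar M^{eq}$ and has finite dp-rank.\qed

\medskip
From now on $\bar M$ is $o$-minimal. The next corollary contains Conjecture A of \cite{EP}. The passage from $U^{00}$ to the lattice $\Gamma$ is taken from that paper.

\begin{Corollary}\label{EPconj}
Let $U$ be a definably generated, locally definable abelian group. Then $U$ has a generic subset and $U^{00}$ exists. There is a subgroup $\Gamma\cong\Z^k$, mapped isomorphically by $\pi$ onto a discrete cocompact subgroup of $L_U$, such that $U/\Gamma$ is a definable group of dimension $\dim U$. If $U$ is connected, it is divisible.
\end{Corollary}
\pf The first assertion is Theorem \ref{dp}. The group $L_U$ is locally compact, abelian and compactly generated, so it has a discrete cocompact subgroup isomorphic to some $\Z^k$. Lift this to $\Gamma\leq U$. Then $\Gamma$ meets each definable set in a finite set, and $U=\Gamma+D$ for some definable $D$. Hence $G=U/\Gamma$ is interpretable, and it is definable by Fact \ref{ed}(i).

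If $U$ is connected then so is $G$, and hence $G$ is divisible \cite{Strz}. For $l\geq1$, the locally definable subgroup $\{lu:u\in U\}$ thus maps onto $G$. So it has countable index and equals $U$.\qed

\begin{Fact}\label{known}
A definably compact definable abelian group is Lie dominated.
\end{Fact}

Over a real closed field this is \cite[Theorem 8.1]{HPP} together with \cite{HP}. In general, the dimension statement is proved in \cite{EMPRT}. The group has $fsg$ (see \cite{ET} and \cite[Section 8]{EPR}), and $fsg$ groups in distal theories, in particular $o$-minimal ones, are compactly dominated (\cite[Chapters 8 and 9]{Guide}, \cite{SimVC}).

\begin{Proposition}\label{abelian}
A complete locally definable abelian group $U$ with a generic subset is Lie dominated.
\end{Proposition}
\pf The generic set generates an open subgroup of countable index, so we may assume that $U$ is definably generated. Let $q:U\to G=U/\Gamma$ be as in Corollary \ref{EPconj}. Then $G$ is complete, that is, definably compact.

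Both $q(U^{00})\leq G$ and $U^{00}\cap q^{-1}(G^{00})\leq U$ are type-definable of bounded index, so $q(U^{00})=G^{00}$. Thus $L_G=L_U/\pi(\Gamma)$. By Fact \ref{known}, $L_U$ is a Lie group of dimension $\dim U$.

Every definable subset of $U$ is a finite union of definable sets $Y$ for which $\pi(Y)-\pi(Y)$ meets $\pi(\Gamma)$ only in $0$. For such a $Y$, the map $q$ is injective on $Y+U^{00}$. So the covering $L_U\to L_G$ maps $\partial Y$ into the null set $\partial q(Y)$.\qed

\section{Central extensions}

\begin{Proposition}\label{ext}
Let $\rho:U\to V$ be a surjective locally definable homomorphism with central kernel $Z$. If $Z$ and $V$ are Lie dominated, so is $U$.
\end{Proposition}
\pf Fix a definable $D$ with $V^{00}\subseteq D\subseteq V$. The cosets of $V^{00}$ contained in $D$ form an open neighbourhood $O$ of $1$ in $L_V$. By saturation and Fact \ref{ed}(i), $\rho$ has a definable section $s$ on $DD$. For $x,y\in D$ put
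$$\kappa(x,y)=s(xy)^{-1}s(x)s(y)\in Z.$$
By Lemmas \ref{prod} and \ref{ae}, there are $C_1,C_2\in O$ and $z\in Z$ with $\kappa(C_1\times C_2)\subseteq zZ^{00}$. The sets
$$A=s(C_1)Z^{00},\qquad B=s(C_2)Z^{00},\qquad C=s(C_1C_2)zZ^{00}$$
satisfy the hypothesis of Lemma \ref{coset}. So $A$ is a left coset of a type-definable subgroup $H$. From the form of $A$ we get $\rho(H)=V^{00}$ and $H\cap Z=Z^{00}$. In particular $H$ has bounded index.

Let $K\leq H$ be type-definable of bounded index. Then $\rho(K)\supseteq V^{00}$ and $K\cap Z\supseteq Z^{00}$, so $K=H$. Hence $H=U^{00}$, and
$$1\to L_Z\to L_U\to L_V\to1$$
is exact. The groups are locally compact and $\sigma$-compact, so this is an extension of topological groups by the open mapping theorem. An extension of a Lie group by a Lie group is a Lie group \cite{MZ}. Its dimension here is $\dim Z+\dim V=\dim U$.

Now let $Y\subseteq U$ be definable. Using translations, it suffices to show that the part of $\partial Y$ above $O$ is null. Put
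$$Y'=\{(x,z)\in D\times Z:s(x)z\in Y\}.$$
By Lemma \ref{ae}, for almost every $C\in O$ the set $s(C)$ lies in a single coset of $U^{00}$. The cosets of $U^{00}$ above such a $C$ are exactly the sets $s(C)zZ^{00}$, $z\in Z$. So the fibre of $\partial Y$ over $C$ is a translate of the fibre of $\partial Y'$ over $C$. By Lemma \ref{prod}, the latter is null in $L_Z$ for almost every $C$. Weil's integration formula finishes the proof.\qed

\section{Linear groups}

In this section $\bar M$ expands a real closed field $R$. Let $\OO$ be the ring of finite elements and $\st:\OO\to\R$ the standard part map. We write $a\lesssim b$ if $|a|\leq Nb$ for some natural number $N$. A {\em box} is a product of nondegenerate closed intervals of $R$ with rational endpoints. The {\em monad} $\m(x)$ of $x\in\OO^k$ is the set of points with the same standard part. Norms are Euclidean. By saturation, a definable subset of $\OO^k$ is bounded by a natural number.

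\begin{Fact}\label{st}
Let $B\subseteq R^k$ be a box.

\noindent (i) Let $Y\subseteq B$ be definable. Outside a closed Lebesgue null subset of $\st B$, every monad lies inside or outside $Y$. If $B$ is a finite union of definable sets, one of them contains a box.

\noindent (ii) Let $f:B\to\OO^l$ be definable. On some smaller box, $f$ is $C^1$, the differential $Df$ is finite, and $\st Df(x)$ is a continuous function of $\st x$.

\noindent (iii) Let $\Phi$ be a definable $C^1$ map from the closed ball of radius $\rho$ about $z\in R^k$ to $R^k$, with $\|D\Phi-I\|\leq1/2$. Then its image contains the ball of radius $\rho/2$ about $\Phi(z)$.
\end{Fact}

Part (i) is from \cite{BO} and \cite[Theorem 10.4]{HPP}. Part (ii) is due to Ma\v r\'\i kov\'a \cite{Mar}; it comes from good cell decomposition, applied to $f$ and its partial derivatives. Part (iii) is the inverse function theorem \cite[Chapter 7]{vdD}.

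\begin{Proposition}\label{linear}
Every subgroup $V$ of $GL_d(\OO)$ generated by a definable set is Lie dominated.
\end{Proposition}

Fix a symmetric definable generating set $X\ni1$. For $0\leq r\leq1$ let
$$V_r=\{g\in V:\|g-1\|\lesssim r\}.$$
This is a normal subgroup of $V$, with $V_1=V$ and $V_0=\{1\}$. Call $S\subseteq V$ {\em large} if each $X^j$ is covered by finitely many right translates of $S$.

A {\em $k$-frame} is a map $c(x)=\gamma_1(x_1)\cdots\gamma_k(x_k)$, defined on a box $B\subseteq R^k$ centred at $0$, such that:
\begin{itemize}
\item each $\gamma_i$ is a definable $C^1$ curve in $V$ with $\gamma_i(0)=1$;
\item $\gamma_i'(t)=r_iu_i(t)$, where $1=r_0\geq r_1\geq\dots\geq r_k>0$, the matrix $u_i(t)$ is finite, and $\st u_i(t)$ is a continuous function of $\st t$;
\item the real matrices $\st u_1(0),\dots,\st u_k(0)$ are linearly independent.
\end{itemize}
The frame is {\em full} if $c(Q)V_{r_k}$ is large for every box $Q\subseteq B$. The $0$-frame, with constant value $1$, is full. Fullness is preserved when $B$ is shrunk.

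We also use the rescaled coordinates $z_i=r_ix_i$ on $B$. Let $A:R^k\to M_d(R)$ be the linear map sending the $i$th basis vector to $u_i(0)$. It has a left inverse $\ell$ with finite coefficients. By shrinking $B$, we can make $\|c-1\|$ and $\|\partial c/\partial z-A\|$ smaller than any given positive rational. So we may and do assume the following.
\begin{itemize}
\item[(a)] In the coordinates $z$, the map $c$ is bi-Lipschitz with finite constants.
\item[(b)] There is a rational $\epsilon_0>0$ such that, whenever $z\in B$ and $\|b-1\|\leq\epsilon_0$, the map
$$\Phi(z')=\ell\bigl(1-c(z')^{-1}c(z)b\bigr)$$
satisfies $\|D\Phi-I\|\leq1/2$ on $B$.
\end{itemize}
For (b), note that $D\Phi$ is close to $\ell A=I$.

\begin{Lemma}\label{step}
Let $c$ be a full $k$-frame. Either $c(Q)$ is large for every box $Q\subseteq B$, or $c$ extends to a full $(k+1)$-frame.
\end{Lemma}
\pf Choose $m$ with $c(B)\subseteq X^m$. The real subspaces $\ker(\st\ell)$ and $\operatorname{im}(\st A)$ are complementary. Choose a rational $\delta\in(0,1/2)$ such that $\ker(\st\ell)\,b^{-1}$ meets $\operatorname{im}(\st A)$ trivially for every real matrix $b$ with $\|b-1\|\leq\delta$. Put
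$$Y=\{y\in X^{4m+2}:\ \ell(y-1)=0,\ \|y-1\|\leq\delta r_k\}.$$
Let $r$ be the largest diameter of a definably connected component of $Y$. Then $r\leq r_k$.

\medskip\noindent
{\em Claim.} $c(Q)V_r$ is large for every box $Q\subseteq B$.

\pf Take a box $Q'$ in the interior of $Q$. By fullness and saturation, $X^{m+1}\subseteq c(Q')S$, where $S$ is a definable subset of $X^{2m+1}$ contained in finitely many balls of radius $\lesssim r_k$. For any rational $\eta>0$, the set $S$ has a finite $\eta r_k$-net $F\subseteq S$. So every $g\in X^{m+1}$ can be written
$$g=c(z)\,b\,f,\qquad z\in Q',\quad f\in F,\quad\|b-1\|\leq C\eta r_k,$$
with $C$ finite and independent of $\eta$ and $g$.

Since $r_i\geq r_k$ for $i\leq k$, in the rescaled coordinates $Q$ contains the ball of radius $\eta_0r_k$ about $z$. Here $\eta_0>0$ is a rational depending only on $Q$ and $Q'$. The map $\Phi$ of (b) has $\Phi(z)=\ell(1-b)$. So if $\eta$ is small enough, Fact \ref{st}(iii) gives $z'\in Q$ with $\Phi(z')=0$ and $\|z'-z\|\leq2\|\ell(1-b)\|$. Put
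$$y=c(z')^{-1}c(z)b=c(z')^{-1}gf^{-1}\in X^{4m+2}.$$
Then $\ell(y-1)=0$, and by (a), $\|y-1\|\leq\delta r_k$ if $\eta$ is small enough. Both conditions on $\eta$ are independent of $g$. We conclude that $X^{m+1}\subseteq c(Q)YF$.

Choosing a point in each component of $Y$, we cover $Y$ by finitely many cosets of $V_r$. Hence
$$X\,c(Q)\subseteq X^{m+1}\subseteq c(Q)V_rF'$$
for some finite $F'$. As $V_r$ is normal, induction gives $X^jc(Q)\subseteq c(Q)V_r(F')^j$ for all $j$. The claim follows.\qed

\medskip
If $r=0$, we have the first alternative. Suppose $r>0$, and take a component of $Y$ of diameter $r$. Some matrix entry maps it onto an interval of length at least $r/d$. By definable choice there is a definable map $\beta$ from $[0,1]$ to this component, along which that entry is affine with slope $r/(2d)$.

Apply Fact \ref{st}(ii) to $(\beta-\beta(0))/r$. On an interval with rational endpoints around some rational $t_0$, the matrix $\beta'/r$ is finite and has continuous standard part. This standard part is nonzero and lies in $\ker(\st\ell)$. Put
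$$\gamma_{k+1}(t)=\beta(t_0+t)\beta(t_0)^{-1},\qquad r_{k+1}=r.$$
By the choice of $\delta$, we have $\st u_{k+1}(0)\notin\operatorname{im}(\st A)$. So $c(x)\gamma_{k+1}(t)$ is a $(k+1)$-frame. Since $\gamma_{k+1}$ takes its values in $V_r$, the Claim says that this frame is full.\qed

\medskip\noindent
{\em Proof of Proposition \ref{linear}.} A $k$-frame has $k\leq d^2$. So Lemma \ref{step} produces a frame $c:B\to V$ such that $c(Q)$ is right generic for every box $Q\subseteq B$. As $c$ is injective, $k=\dim V$. If $k=0$, all definable subsets of $V$ are finite and there is nothing to prove. Assume $k>0$, and use the coordinates $x$ from now on.

Suppose $\phi$ is a definable $C^1$ map from an open subset of $B$ to $B$, with $c(\phi(x))=g\,c(x)\,h$ for some $g,h\in V$. Then
\begin{equation}\label{jac}
\det D\phi\ \text{ is a unit of }\OO.
\end{equation}
Indeed, by (a), $\phi$ is bi-Lipschitz with finite constants in the rescaled coordinates. Rescaling source and target in the same way does not change the determinant.

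We now pass to a generic piece of the multiplication, in the manner of Weil's group chunk argument. Finitely many right translates of $c(B)$ cover $c(B)c(B)$. By Fact \ref{st}(i) and (ii), there are $f\in V$ and boxes $Q_1,Q_2\subseteq B$ such that
$$\sigma(x,y)=c^{-1}\bigl(c(x)c(y)f^{-1}\bigr)$$
is defined and $C^1$ on a box containing $Q_1\times Q_2$ in its interior, with $D\sigma$ finite and of continuous standard part. By (\ref{jac}), both partial differentials of $\sigma$ lie in $GL_k(\OO)$. Shrinking the boxes, we may assume that the induced real map $\bar\sigma$ is Lipschitz, and uniformly bi-Lipschitz in its first variable. By Fact \ref{st}(iii), for $x\in Q_1$ and $y\in Q_2$,
$$\sigma(x,\m(y))=\m(\sigma(x,y))=\sigma(\m(x),y).$$
So Lemma \ref{coset} applies to $c(\m(x))$, $c(\m(y))$ and $c(\m(\sigma(x,y)))f$. The subgroup $H$ that it provides is determined by either of the first two sets, so it depends on neither $x$ nor $y$. It is type-definable, and
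\begin{equation}\label{monads}
c(\m(y))=Hc(y),\qquad c(\m(\sigma(x,y)))f=c(x)Hc(y).
\end{equation}

\noindent
{\em Claim 1.} $H=V^{00}$.

\pf The right generic set $c(Q_2)$ meets at most $2^{\aleph_0}$ right cosets of $H$, so $H$ has bounded index. Let $K$ be type-definable of bounded index, and let $D\supseteq K$ be definable. Finitely many right translates of $D$ cover $c(Q_2)$. By Fact \ref{st}(i), one of them contains a set $c(\m(y))=Hc(y)$. So $H\subseteq DD^{-1}$. As $D$ was arbitrary, $H\subseteq K$.\qed

\medskip
By (\ref{monads}), $\pi\circ c$ induces a continuous injection $\theta:\st Q_2\to L_V$. Countably many translates of its compact image cover $L_V$, so the image has interior by Baire's theorem. Hence $L_V$ is locally homeomorphic to $\R^k$. It is therefore a Lie group of dimension $k$ \cite{MZ}.

\medskip\noindent
{\em Claim 2.} $\theta$ maps Lebesgue null sets to null sets.

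\pf Let $E\subseteq\st Q_2$ have diameter at most $\epsilon<1$. Suppose that $\pi(c(x))\theta(\bar y)=\pi(c(x'))\theta(\bar y')$, with $x,x'\in Q_1$ and $\bar y,\bar y'\in E$. By (\ref{monads}), $\bar\sigma(\st x,\bar y)=\bar\sigma(\st x',\bar y')$. So $\|\st x-\st x'\|\leq C\epsilon$, for a constant $C$. Thus the compact set $\pi(c(B)c(B))$ contains at least a constant times $\epsilon^{-k}$ disjoint left translates of $\theta(E)$. For compact $E$, the left Haar measure of $\theta(E)$ is therefore $O(\epsilon^k)$. The claim follows by covering a null set with small cubes.\qed

\medskip
Finally let $Y\subseteq V$ be definable. By (\ref{monads}), Claim 2, and Fact \ref{st}(i) applied to $c^{-1}(Y)$, the set $\partial Y\cap\theta(\st Q_2)$ is null. This applies also to all right translates of $Y$, so $\partial Y$ is null.\qed

\section{The adjoint representation}

For the next two lemmas, $\bar M$ still expands a real closed field $R$. A locally definable group $U$ then has a $C^2$ structure, a Lie algebra $\g$, and a locally definable adjoint representation $\Ad:U\to GL(\g)$ with differential $\ad$. If $U$ is connected, the kernel of $\Ad$ is the centre, since a definable map with zero differential on a definably connected manifold is constant. See \cite{OPP} and \cite{PPS}. An eigenvalue, which lies in $R(\sqrt{-1})$, is {\em finite} if its modulus is in $\OO$.

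\begin{Lemma}\label{eigen}
Let $U$ be connected and complete, with a generic subset $Y$. Then every eigenvalue of every $\Ad(g)$ is finite.
\end{Lemma}
\pf Suppose that the largest modulus $a$ of an eigenvalue of $\Ad(g)$ is infinite. Let $\n\subseteq\g$ be the $R$-subspace corresponding to the generalized eigenspaces for the eigenvalues of modulus $a$. The bracket multiplies eigenvalues. So $\n$ is abelian, and $\ad\xi$ is nilpotent for $\xi\in\n$. If $\ad\xi=0$, then $u\mapsto\Ad(u)\xi$ has zero differential, so $\Ad(g)\xi=\xi$. Hence $\ad$ is injective on $\n$.

It follows that $e(\xi)=\exp(\ad\xi)$ is a polynomial embedding of $(\n,+)$ in $GL(\g)$, with polynomial inverse on its image. If $T$ is the restriction of $\Ad(g)$ to $\n$, then
$$e(T\xi)=\Ad(g)e(\xi)\Ad(g)^{-1}.$$

The map $(u,\xi)\mapsto\Ad(u)e(\xi)$ has differential $(\eta,\zeta)\mapsto\Ad(u)\ad(\eta+\zeta)e(\xi)$, which has constant rank. So its fibre through $(1,0)$ is a submanifold, and the tangent space of this fibre projects onto $\n$. Consequently $e$ maps some ball about $0$ into a definable subset of $\Ad(U)$.

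Let $W=e^{-1}(\Ad(Y^{-1}Y))$. It is bounded in $R$, because $U$ is complete. Suppose $S\subseteq\n$ is definable and $e(S)$ lies in a definable subset of $\Ad(U)$. Then finitely many left translates of $\Ad(Y)$ cover $e(S)$, so finitely many translates of $W$ cover $S$. In particular $W$ has interior, and the largest diameter $r$ of a component of $W$ is positive. If such an $S$ is also definably connected, its diameter is $\lesssim r$, as one sees by projecting to the coordinate axes.

Apply this to the sets $T^jS_0$, where $S_0$ is a component of $W$ of diameter $r$. We obtain $v\in S_0-S_0$ with $\|v\|>r/2$ and $\|T^jv\|\lesssim r$ for each $j$. All eigenvalues of $T^{-1}$ are infinitesimal. So the Cayley--Hamilton theorem gives $v=\sum_{j=1}^{\dim\n}c_jT^jv$ with all $c_j$ infinitesimal. This contradicts $\|v\|>r/2$.\qed

\begin{Lemma}\label{lattice}
Let $V\leq GL_d(R)$ be generated by a bounded symmetric definable set $X$. Suppose that all elements of $V$ have finite eigenvalues. Then $V$ is conjugate to a subgroup of $GL_d(\OO)$.
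\end{Lemma}
\pf Choose a basis $x_1,\dots,x_s\in X$ of the linear span of $X$ whose determinant has absolute value at least half the supremum over all such bases. By Cramer's rule, $X\subseteq\sum_i\OO x_i$. So the $\OO$-algebra $\mathcal A$ generated by the $x_i$ contains $V$. Every word in the $x_i$ lies in $V$, and so is integral over $\OO$.

Shirshov's theorem \cite[Section 4.2]{Rowen} says that a finitely generated algebra over a commutative ring, which satisfies a monic polynomial identity and in which all words in the generators are integral, is a finitely generated module. It applies to the matrix algebra $\mathcal A$. Hence $\mathcal A\cdot\OO^d$ is a finitely generated, $V$-invariant $\OO$-submodule of $R^d$. As $\OO$ is a valuation ring, this module is free of rank $d$. Use a basis of it as a basis of $R^d$.\qed

\medskip
We now let $\bar M$ be an arbitrary $o$-minimal structure. A point $x$ is {\em nontrivial} if, for some open interval $I\ni x$, there is a definable continuous function on $I\times I$ which is strictly monotone in each variable. By the Trichotomy Theorem \cite{PS}, the structure induced near a nontrivial point is either an ordered vector space over an ordered division ring, or an $o$-minimal expansion of a real closed field. Intervals are stably embedded. The following argument is a local version of the analysis of centreless definable groups in \cite{PPS}.

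\begin{Proposition}\label{trich}
Let $U$ be a connected locally definable group. There are real closed fields $R_1,\dots,R_l$ definable on intervals of $\bar M$, locally definable groups $V_i\leq GL_{d_i}(R_i)$, and a surjective locally definable homomorphism $U\to V_1\times\dots\times V_l$ whose kernel is the centre of $U$.
\end{Proposition}
\pf Name the parameters of $U$ and its charts. Here a {\em generic point} is a point of maximal $o$-minimal dimension. For $x,y\in\bar M$, write $x\sim y$ if a definable homeomorphism between open intervals sends $x$ to $y$. By cell decomposition, near a generic point a definable function is, in each variable, constant or strictly monotone. Hence:

\medskip\noindent
$(\dagger)$ If $f$ is an $A$-definable function and $x=(x_1,\dots,x_m)$ is generic over $A$, then near $x$ the function $f$ depends only on the coordinates with $x_i\sim f(x)$.

\medskip
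Let $u$ be a generic point of $U$, read in a chart, and let $\kappa$ be a $\sim$-class. The {\em $\kappa$-slice} at $u$ is the germ obtained by varying only those coordinates of $u$ which lie in $\kappa$. If $u$ is generic over $g$, then by $(\dagger)$ left and right translation by $g$ carry the $\kappa$-slice at $u$ onto the $\kappa$-slices at $gu$ and $ug$. So the $\kappa$-slice at $u$ is $uS_\kappa$, for a germ $S_\kappa$ at $1$ which does not depend on $u$. (To compare two generic points, pass through a third which is generic over both.) Moreover $uS_\kappa g=ugS_\kappa$, so $S_\kappa$ is invariant under conjugation by every $g\in U$.

Let $u,v$ be independent generic points. By $(\dagger)$, near $(u,v)$ the $\kappa$-coordinates of a product depend only on the $\kappa$-coordinates of the factors. Use $s\mapsto us$ as a chart at $1$. The identity $u(ss')v=(us)(s'v)$ then shows that the germ of $U$ at $1$ is the direct product of the local groups $S_\kappa$.

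Multiplication is a local homeomorphism in each variable. So each coordinate of $uv$ is strictly monotone in some coordinate of $u$ and in some coordinate of $v$, all three lying in the same class. Thus every class $\kappa$ which occurs consists of nontrivial points. Moving all the $\kappa$-coordinates to one point of $\kappa$, we may regard $S_\kappa$ as a local group on a power of a small interval. There are two cases.

Suppose that the induced structure is a vector space. By quantifier elimination, a definable family of sets in an ordered vector space has only finitely many germs at a given point. So the elements of a definable subset of $U$ induce only finitely many automorphisms of the germ $S_\kappa$. As $U$ is connected, it acts trivially on $S_\kappa$.

Suppose that the induced structure expands a field $R_\kappa$. Translating a generic chart to the identity gives $S_\kappa$ a $C^2$ structure, in which definable local automorphisms are $C^1$. Differentiating conjugation at $1$ gives a locally definable homomorphism $\Ad_\kappa:U\to GL_{d_\kappa}(R_\kappa)$. Its kernel consists of the elements acting trivially on $S_\kappa$.

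Let $\rho$ be the product of the maps $\Ad_\kappa$. An element of $\ker\rho$ has an open, relatively definable centralizer, and so is central. Thus $\ker\rho$ is the centre. It remains to see that $V=\rho(U)$ is a product.

All points of $R_\kappa$ lie in $\kappa$, by translation in the field. Take a parameter set $A$ over which the fields are defined, and tuples $a_\kappa$ from the various $R_\kappa$. By $(\dagger)$, an element of $R_\kappa$ which is definable over $A$ and all these tuples is definable over $Aa_\kappa$. Since $1$-types are determined by cuts, the types $tp(a_\kappa/A)$ together determine the joint type. By compactness, every definable subset of $V$ is a finite union of products $\prod_\kappa P_\kappa$ with $P_\kappa\subseteq GL_{d_\kappa}(R_\kappa)$.

Let $V_\kappa$ be the intersection of $V$ with the $\kappa$th factor. For a nonempty product as above, $P_\kappa^{-1}P_\kappa\subseteq V_\kappa$. So $\prod_\kappa V_\kappa$ has countable index in $V$, and it equals $V$ by connectedness.\qed

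\section{Proof of the main theorem}

\begin{Theorem}\label{main}
Let $U$ be a connected locally definable group in a saturated $o$-minimal structure $\bar M$. The following are equivalent.

\noindent (i) $U$ is generated by a definably compact approximate subgroup.

\noindent (ii) $U$ has $fsg$.

\noindent (iii) $U^{00}$ exists, and $U/U^{00}$ is a Lie group of dimension $\dim U$ which compactly dominates $U$.

\noindent If $\bar M$ expands a real closed field, they are also equivalent to:

\noindent (iv) $U$ is generated by a definably compact set, and every eigenvalue of every $\Ad(g)$, $g\in U$, is finite.
\end{Theorem}
\pf Recall that (i) says that $U$ is complete and has a generic subset, and (iii) says that $U$ is Lie dominated. Proposition \ref{fsg} gives (iii)$\Rightarrow$(ii)$\Rightarrow$(i). Let $Z$ be the centre of $U$.

Suppose first that $\bar M$ expands a real closed field. Lemma \ref{eigen} gives (i)$\Rightarrow$(iv). Assume (iv). Then $V=\Ad(U)$ is generated by a bounded symmetric definable set. By Lemma \ref{lattice} and Proposition \ref{linear}, $V$ is Lie dominated, and in particular has a generic subset. By Corollary \ref{centralgen}, $U$ has a generic subset, and hence so does $Z$. As $Z$ is complete, it is Lie dominated by Proposition \ref{abelian}. Proposition \ref{ext} now gives (iii).

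Finally let $\bar M$ be arbitrary, and assume (i). Take $U\to\prod_iV_i$ from Proposition \ref{trich}. Each $V_i$ is an image of $U$, so it is connected and complete and has a generic subset. It is locally definable in the stably embedded $o$-minimal field $R_i$. By the case just proved, $V_i$ is Lie dominated. By Lemma \ref{prod}, so is $\prod_iV_i$. Again $Z$ is complete and has a generic subset, so Propositions \ref{abelian} and \ref{ext} give (iii).\qed

\medskip
For nilpotent groups, the approximate subgroup hypothesis is automatic.

\begin{Corollary}
A connected nilpotent locally definable group which is generated by a definably compact set has $fsg$ and is Lie dominated.
\end{Corollary}
\pf It is complete, and it has a generic subset by Corollary \ref{centralgen}.\qed

\medskip\noindent
{\bf Remarks}

\noindent 1. Connectedness is not needed for (i)$\Rightarrow$(iii). The identity component of $U$ is relatively definable of countable index. It is complete and has a generic subset, so the theorem applies to it.

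\noindent 2. Let $R$ be a saturated real closed field and $t\geq2$. Let $U_t\leq SL_2(R)$ be generated by the matrices of norm at most $t$, which form a definably compact, definably connected set. If $t$ is finite, then $U_t=SL_2(\OO)$, with Lie quotient $SL_2(\R)$. If $t$ is infinite, then $\operatorname{diag}(t,t^{-1})\in U_t$ violates (iv). So $U_t$ has no generic subset, and $U_t^{00}$ does not exist. Thus Question 1.12 of \cite{BEP}, which asks whether every definably generated group has a generic subset, has a negative answer. For connected groups generated by a definably compact set over a field, (iv) says exactly when the answer is positive.

\noindent 3. We have not determined $U/U^{00}$ for groups which are not complete; by the theorem, (iii) always fails for them. Nor does the proof answer the question in Section 5 of \cite{HPP} of whether every $o$-minimal theory is amenable for volumes. The frames of Section 5 above were introduced in order to do without such a volume.

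\end{document}
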